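# Weyl's law for the eigenvalues of nonselfadjoint fractional elliptic operators on almost every domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Dirichlet realizations of nonselfadjoint elliptic operators of order $2a>0$, a Weyl formula is known for the singular values. We prove one for the eigenvalues themselves. The operators have constant coefficients, and include all homogeneous strongly elliptic differential operators and their strongly elliptic fractional powers. For almost every $C^\infty$ perturbation of any given smooth bounded domain, the eigenvalues obey Weyl's law in sectors of the complex plane, with a power saving in the remainder, and the root vectors are complete. Only the shape of the domain is varied. An exceptional set is necessary: for some of these operators the spectrum on the ball is real, while on almost every nearby domain it spreads over a sector.

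## Introduction

This paper is about the eigenvalues of nonselfadjoint elliptic Dirichlet problems, of fractional as well as integer order. Chapter 1 fixes the setting. Chapter 2 derives a Weyl law in the complex plane from a weak bound on the resolvent. Chapter 3 studies the boundary values of approximate eigenfunctions. Chapter 4 proves the resolvent bound for almost every smooth domain and contains the main result, Theorem 4.4.

Let $P=p(D)$, where $p$ is smooth away from $0$, even and homogeneous of degree $2a>0$, with $\operatorname{Re}p>0$. Let $A_\Omega$ be its Dirichlet realization on a smooth bounded set $\Omega\subset\mathbb R^n$, $n\ge2$. By a theorem of Grubb [G15b, Th. 2.7], which also covers variable coefficients, the singular values satisfy
$$
s_j(A_\Omega)\sim (j/C_\Omega)^{2a/n},\qquad C_\Omega=\frac{|\Omega|}{n(2\pi)^n}\int_{|\xi|=1}|p|^{-n/2a}\,dS. \tag{0.1}
$$
For real $p$ these are the eigenvalues, and for the fractional Laplacian second terms are known, see Frank and Geisinger [FG16] and Ivrii [I16]. When $\arg p$ is not constant, (0.1) gives only an upper bound for the number of eigenvalues. Weyl's law would say that the number of eigenvalues with $|\lambda|\le\rho$ and $\alpha\le\arg\lambda\le\beta$ is
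$$
N(\rho;\alpha,\beta)=\frac{|\Omega|\,\rho^{n/2a}}{n(2\pi)^n}\int_{|\xi|=1,\ \alpha\le\arg p\le\beta}|p|^{-n/2a}\,dS+O(\rho^{n/2a-\delta}) \tag{0.2}
$$
for some $\delta>0$.

We prove (0.2) for almost every smooth domain. In particular, $|\lambda_j|\sim s_j$. We also prove that the root vectors then span $L_2(\Omega)$. The admitted symbols include the homogeneous strongly elliptic polynomials and their strongly elliptic powers, and for each $a$ they are $C^\infty$-dense among all the symbols above. The formula cannot hold for every domain: for $p=(|\xi|^2+c(\xi_1+i\xi_2)^2)^a$ the eigenvalues on the ball are real (Theorem 2.3).

*Earlier work.* For elliptic operators far from selfadjoint ones, Agranovich and Markus [AM89] gave conditions under which the counting function has the expected order of growth. Weyl's law can fail entirely, as in Seeley's example [Se86]. The classical completeness argument (Agmon [A62]) requires the sector containing the values of $p$ to have opening less than $2a\pi/n$. No such restriction is made here.

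Hager [H06] discovered that small random perturbations restore Weyl's law. Sjöstrand [Sj09] treated random potentials in several dimensions, for operators equal to their transpose. The closest result to ours is that of Bordeaux Montrieux and Sjöstrand [BS10]: almost sure Weyl asymptotics for elliptic differential operators on closed manifolds, after addition of a random potential. See also Bertoni [B26] for quantized tori. In these works the operator is perturbed in the interior.

For lattice models, physicists have observed that the spectrum depends on the shape of the sample [ZYF22], and have predicted a universal density for generic shapes [WSW24]. We know of no earlier proof, even for second-order differential operators, that varying the shape alone produces Weyl's law.

*About Chapter 2.* The eigenvalues are counted through the logarithm of a determinant, which is estimated by singular values. This is the method of Girko [Gi84], also used in [Sj09, BS10].

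*About Chapter 3.* The first variation of the problem with respect to the domain is an integral of the square of $(u/d^a)|_{\partial\Omega}$, where $d$ is the distance to the boundary. This boundary value may be very small. If it is, the transmission spaces of [G15a] allow us to show that the derivatives of $u$ are again close to approximate eigenfunctions, and we prove that this can be repeated only a bounded number of times. Boundary variations are a classical tool for qualitative genericity results, see Henry [He05]. Here quantitative estimates are needed.

*About Chapter 4.* Approximate eigenfunctions belonging to different nearby domains are almost orthogonal with respect to the first variation. This gives an estimate in the spirit of Wegner [W81], without any monotonicity or selfadjointness.

## 1. Preliminaries

### 1.1 The operators

Throughout, $n\ge2$, and $\Omega\subset\mathbb R^n$ is open and bounded with $C^\infty$ boundary and interior unit normal $\nu$. The function $d\in C^\infty(\overline\Omega)$ is positive in $\Omega$ and equals the distance to $\partial\Omega$ near $\partial\Omega$. Restriction to $\Omega$ is denoted $r^+$, and extension by zero $e^+$. We write $H^s=H^s(\mathbb R^n)$, $\dot H^s(\overline\Omega)$ for its elements supported in $\overline\Omega$, and $\overline H^s(\Omega)=r^+H^s$. The duality $\langle\cdot,\cdot\rangle$ between $\overline H^{-s}(\Omega)$ and $\dot H^s(\overline\Omega)$ is taken *bilinear*.

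**Assumption 1.1.** *Let $m\ge1$ and $m'\ge0$ be integers, and let $J=2m+2m'$. Let $Q$ be a homogeneous complex polynomial of degree $J$ with $\operatorname{Re}Q(\xi)>0$ for $\xi\ne0$, and put $q=Q/|\xi|^{2m'}$. Let $b>0$ and $a=mb$. The symbol is $p=\Psi(q)$, where either*

(i) *$\Psi(w)=w^b$, and $b|\arg q|<\pi/2$; or*

(ii) *$\Psi(w)=|w|^{b-1}w$.*

This is assumed from now on. Case (i) with $m'=0$ gives the differential operators and their powers. Case (ii) with $m=1$ gives the density mentioned in the introduction: given an even symbol $p$, approximate $|p|^{1/a-1}p$ on the unit sphere by even polynomials.

Choose $\theta<\pi/2$ with $|\arg q|<\theta$, and with $b\theta<\pi/2$ in case (i). Let $S=\{w\ne0:|\arg w|\le\theta\}$. On $S$ the real differential of $\Psi$ satisfies $\operatorname{Re}(\bar\eta\, D\Psi(w)\eta)\ge c|w|^{b-1}|\eta|^2$. In case (i) this holds because $|b-1|\theta<\pi/2$. In case (ii), $D\Psi(w)$ is symmetric with eigenvalues $|w|^{b-1}$ and $b|w|^{b-1}$. Integration along a segment gives
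$$
\operatorname{Re}\big[(\Psi(w_1)-\Psi(w_2))\overline{(w_1-w_2)}\big]\ge c(|w_1|+|w_2|)^{b-1}|w_1-w_2|^2,\quad w_1,w_2\in S. \tag{1.1}
$$

Let $V=\dot H^a(\overline\Omega)$ and $V'=\overline H^{-a}(\Omega)$. Since $p$ is even and $\Omega$ is bounded,
$$
\langle Pu,v\rangle=\langle Pv,u\rangle,\qquad \operatorname{Re}\langle Pu,\bar u\rangle\ge c_0\|u\|_V^2,\qquad u,v\in V. \tag{1.2}
$$
Hence $r^+P\colon V\to V'$ has an inverse $G$. The Dirichlet realization $A=A_\Omega$ is $r^+P$ with domain $GL_2(\Omega)$. It has compact resolvent. Its eigenvalues $\lambda_j$ are repeated according to algebraic multiplicity and ordered by modulus.

The numerical range of $A$ lies in a sector strictly smaller than $\Psi(S)$. So for some $c_1>0$,
$$
\|(A-z)^{-1}\|\le C(1+|z|)^{-1}\quad\text{if }|z|\le c_1\text{ or }z\notin\Psi(S). \tag{1.3}
$$
At an eigenvalue we put $\|(A-z)^{-1}\|=\infty$.

We shall use the following consequence of Bessel's inequality. Let $\mathcal N\subset L_2(\Omega)$ be a subspace such that, for each $u\in\mathcal N$, at least half of $\int|\hat u|^2$ comes from a fixed set $Z$. Then
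$$
\dim\mathcal N\le2(2\pi)^{-n}|\Omega||Z|. \tag{1.4}
$$
Indeed, $\sum|\hat u_i(\xi)|^2\le|\Omega|$ for every orthonormal system $(u_i)$ in $L_2(\Omega)$.

### 1.2 Transmission spaces

A classical pseudodifferential operator is called *even* if its homogeneous symbol terms satisfy $p_j(x,-\xi)=(-1)^jp_j(x,\xi)$. This property is invariant under diffeomorphisms. A strongly elliptic even operator of order $2a$ has type $a$ and factorization index $a$. Our $P$ is such an operator, up to a term with smooth kernel.

Let $\mathcal E_\mu=e^+d^\mu C^\infty(\overline\Omega)$ for $\mu>-1$. We need the following results of Grubb on Hörmander's spaces $H^{a(s)}=H^{a(s)}(\overline\Omega)$, $s\ge a$. Items (a)–(c) are from [G15a, Sections 1, 4, 5]. Item (d) is the case of the Green's formula of [G18] in which one function has zero Dirichlet trace.

**(a)** $H^{a(s)}=\Lambda_+^{(-a)}e^+\overline H^{s-a}(\Omega)$, with an order-reducing isomorphism independent of $s$. These spaces therefore decrease with $s$ and satisfy the usual interpolation inequalities. They contain $\mathcal E_a$ densely, and equal $\dot H^s(\overline\Omega)$ when $s<a+\frac12$.

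**(b)** For every even operator $P$ of order $2a$, the map $r^+P\colon H^{a(s)}\to\overline H^{s-2a}(\Omega)$ is bounded. If $P$ is strongly elliptic, then $H^{a(s)}=\{u\in V:r^+Pu\in\overline H^{s-2a}(\Omega)\}$. Thus $G\colon\overline H^{s-2a}(\Omega)\to H^{a(s)}$ is bounded.

**(c)** For $s>a+\frac12$, the map $\gamma u=(u/d^a)|_{\partial\Omega}$ extends to a bounded surjection $H^{a(s)}\to H^{s-a-1/2}(\partial\Omega)$. If also $s<a+\frac32$, its kernel is $\dot H^s(\overline\Omega)$.

**(d)** For $w\in\mathcal E_{a-1}$ and $v\in\mathcal E_a$,
$$
\int_\Omega(Pw\,v-w\,Pv)\,dx=-\Gamma(a)\Gamma(a+1)\int_{\partial\Omega}p(\nu)\,\frac{w}{d^{a-1}}\,\gamma v\,dS.
$$

### 1.3 A probability space of domains

Let $\Omega_0$ be any smooth bounded open set. Choose an open cube containing $\overline\Omega_0$, and a real cutoff $\chi_0$ supported in the cube and equal to $1$ near $\overline\Omega_0$. Let $X_1,X_2,\dots$ be the vector fields $\chi_0fe_i$, where $f$ runs through the real trigonometric basis of the cube, listed by increasing frequency. Then $\|X_k\|_{C^L}\le C_Lk^L$. Every smooth complex vector field $X$ has an expansion
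$$
X=\sum_kc_kX_k\ \text{ on }\overline\Omega_0,\qquad \sum_kk|c_k|\le C\|X\|_{C^{2n+1}}. \tag{1.5}
$$
Choose numbers $0<\varepsilon_k\le1$ such that, for some $B>1$ and $c>0$,
$$
\varepsilon_k=O(k^{-\infty}),\qquad \varepsilon_k\ge c\,e^{-(\log k)^B},\qquad \sum_k\varepsilon_k\|DX_k\|_\infty\le\tfrac12. \tag{1.6}
$$
An example is $\varepsilon_k=\varepsilon e^{-(\log k)^2}$ with $\varepsilon$ small. Let the $\omega_k$ be independent and uniformly distributed in $[-1,1]$, and put
$$
\Phi_\omega=\operatorname{id}+\sum_k\varepsilon_k\omega_kX_k,\qquad \Omega_\omega=\Phi_\omega(\Omega_0). \tag{1.7}
$$
The $\Phi_\omega$ are diffeomorphisms. They depend continuously in $C^\infty$ on $\omega$ in the compact space $[-1,1]^{\mathbb N}$.

The map $U_\omega u=(\det D\Phi_\omega)^{1/2}u\circ\Phi_\omega$ is unitary in $L_2$ and preserves the bilinear duality. We give the spaces over $\Omega_\omega$ the norms carried over from $\Omega_0$ by $U_\omega$. For Sobolev spaces these are uniformly equivalent to the usual norms. Put $P_\omega=U_\omega PU_\omega^{-1}$, $V_0=\dot H^a(\overline\Omega_0)$ and $Y_k=X_k\circ\Phi_\omega^{-1}$. For a vector field $Y$, write $\mathcal Y=Y\cdot\nabla+\frac12\operatorname{div}Y$.

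**Lemma 1.2.** *The constants in* (1.2), (1.3) *and* (a)–(c)*, for $P$ on $\Omega_\omega$, can be taken independent of $\omega$. As a function of $y=\varepsilon_k\omega_k$, the operator $r^+P_\omega\colon V_0\to V_0'$ has the derivative*
$$
r^+U_\omega[\mathcal Y_k,P]U_\omega^{-1}. \tag{1.8}
$$
*This derivative is continuous in $\omega$. Its norm, and its Lipschitz constant in $y$, are at most $Ck^C$.*

*Proof.* The statements about (1.2) and (1.3) are clear.

After multiplication by a cutoff on both sides, $P_\omega$ is an even classical operator, strongly elliptic near $\overline\Omega_0$. It depends continuously on $\omega$ in the Fréchet space of such operators. By (b), $U_\omega$ identifies the spaces $H^{a(s)}$ over $\Omega_\omega$ and $\Omega_0$. By the closed graph theorem, $r^+P_\omega\colon H^{a(s)}\to\overline H^{s-2a}$ is norm continuous in $\omega$. It is invertible for each $\omega$, so the inverses are uniformly bounded, by compactness. Under $U_\omega$ the trace $\gamma$ changes by a smooth positive factor depending continuously on $\omega$. This proves the first assertion.

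On test functions $\partial_yU_\omega=U_\omega\mathcal Y_k$, which gives (1.8). The second derivative is obtained in the same way from $[\mathcal Y_k,[\mathcal Y_k,P]]+[\partial_y\mathcal Y_k,P]$. All these commutators have order $2a$, with bounds involving finitely many derivatives of $X_k$. ∎

## 2. A resolvent criterion for Weyl's law

In this chapter $\Omega$ is fixed, and $\|\cdot\|_\ell$ denotes a Schatten norm.

### 2.1 Comparison with the free resolvent

Let $0<h\le1$, and let $\Pi$ be multiplication by $1_\Omega$. In $L_2(\mathbb R^n)$ consider
$$
T=e^+(1+h^{2a}A)^{-1}r^+,\qquad T_0=t(hD),\quad t=(1+p)^{-1},\qquad \Xi=\langle hD\rangle^a .
$$
Both $T$ and $T_0$ are contractions. The operators $\Xi T_0\Xi$ and, by the Lax–Milgram lemma, $\Xi T\Xi$ are bounded uniformly in $h$.

Fix an integer $\ell\ge2$ with $\ell>n/a$. The standard Schatten estimates for operators $f(x)g(D)$ [Si05, Th. 4.1, 4.5] give, for measurable $Z$ and $1\le i\le\ell$,
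$$
\|1_Z\Xi^{-1}\|_\ell\le C(|Z|h^{-n})^{1/\ell},\qquad \|\Pi\Xi^{-i}\|_{\ell/i}\le Ch^{-ni/\ell}. \tag{2.1}
$$
In particular, $\|T\|_\ell\le Ch^{-n/\ell}$.

**Lemma 2.1.** *There is $\delta_0>0$ with the following property. Let $W$ be a product of $j$ factors $T$ or $T^*$, and let $W_0$ be the same product formed with $T_0$. Then*
$$
\|(W-W_0)\Pi\|_\ell\le Cjh^{\delta_0-n/\ell},\qquad \|\Pi(W-W_0)\Pi\|_1\le Cjh^{\delta_0-n}\ \text{ if }j\ge\ell. \tag{2.2}
$$

*Proof.* Let $P_h=p(hD)$. Take $\chi\in C_0^\infty(\Omega)$ equal to $1$ where $d\ge\eta$, with $|\partial^\alpha\chi|\le C_\alpha\eta^{-|\alpha|}$. Both $T(1+P_h)$ and $T_0(1+P_h)$ act as the identity on $V$. Hence $(T-T_0)(1+P_h)\chi=0$, and
$$
(T-T_0)\Pi=(T-T_0)(1-\chi)\Pi-(T-T_0)[P_h,\chi]T_0\Pi .
$$
With $\kappa=\min\{1,2a\}$ we have
$$
|p(\xi)-p(\xi')|\le C|\xi-\xi'|^\kappa\langle\xi-\xi'\rangle^a\langle\xi\rangle^a\langle\xi'\rangle^a .
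$$
Young's inequality on the Fourier side then gives $\|\Xi^{-1}[P_h,\chi]\Xi^{-1}\|\le Ch^\kappa\eta^{-C}$. By (2.1),
$$
\|(T-T_0)\Pi\|_\ell\le Ch^{-n/\ell}(\eta^{1/\ell}+h^\kappa\eta^{-C}).
$$
Taking $\eta$ to be a small power of $h$ proves the first estimate for $W=T$. The proof for $T^*$ is the same, with $\bar p$ in place of $p$.

In general, with $T_i$ and $T_{0,i}$ denoting the factors,
$$
(W-W_0)\Pi=\sum_{i=1}^jT_{0,1}\cdots T_{0,i-1}(T_i-T_{0,i})\Pi\,T_{i+1}\cdots T_j .
$$
This gives the first estimate. For the second, multiply by $\Pi$ on the left and use Hölder's inequality. Apply (2.1) to the first $i'=\min\{i-1,\ell-1\}$ factors, and the bound for $\|T\|_\ell$ to $\ell-1-i'$ of the factors on the right. ∎

### 2.2 Eigenvalues and root vectors

**Theorem 2.2.** *Assume that for every $\varepsilon>0$,*
$$
\int_{|z|\le\rho}\log^+\|(A-z)^{-1}\|\,d^2z=O(\rho^{2+\varepsilon})\quad\text{for }\rho\to\infty. \tag{2.3}
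$$
*Then* (0.2) *holds, with some $\delta=\delta(\alpha,\beta)>0$, whenever $-\frac\pi2\le\alpha<\beta\le\frac\pi2$ and $\arg p$ is not identically $\alpha$ or $\beta$. Moreover, the root vectors of $A$ span a dense subspace of $L_2(\Omega)$.*

*Proof.* Let $E(\mu)=(1-\mu)\exp\sum_{i=1}^{\ell-1}\mu^i/i=1+O(\mu^\ell)$, and let $c_\Omega=(2\pi)^{-n}|\Omega|$. Define
$$
\phi_h(\zeta)=h^n\log|\det E(\zeta T)|,\qquad \phi_0(\zeta)=c_\Omega\int\log|E(\zeta t(\xi))|\,d\xi .
$$
The determinant is entire in $\zeta$, and its zeros are the points $1+h^{2a}\lambda_j$. Hence for $\varphi\in C_0^2(\mathbb C)$,
$$
h^n\sum_j\varphi(h^{2a}\lambda_j)-c_\Omega\int\varphi(p(\xi))\,d\xi=\frac1{2\pi}\int(\phi_h-\phi_0)(1+z)\,\Delta\varphi(z)\,d^2z. \tag{2.4}
$$
We estimate $\phi_h-\phi_0$ for small $h$, uniformly for $\zeta=1+z$ in a compact set $K$.

*Step 1: a regularized logarithm.* Let $H=E(\zeta T)^*E(\zeta T)$ and $H_0=E(\zeta T_0)^*E(\zeta T_0)$, so that $\phi_h=\frac12h^n\operatorname{tr}\log H$. The operator $H$ commutes with $\Pi$, and $H-I$ is a rapidly convergent series of products $W$ with at least $\ell$ factors. Thus (2.2) holds for $H-H_0$, without the factor $j$. By (2.1), with $\ell'=\ell/(\ell-1)$,
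$$
\|H-I\|_1\le Ch^{-n},\qquad\|\Pi(H_0-I)\|_{\ell'}\le Ch^{-n/\ell'} .
$$
For $s>0$,
$$
\Pi\Big(\frac{H-I}{H+s}-\frac{H_0-I}{H_0+s}\Big)\Pi=\Big[\Pi(H-H_0)\Pi-\Pi\frac{H_0-I}{H_0+s}(H-H_0)\Pi\Big](H+s)^{-1},
$$
and this has trace norm at most $Ch^{\delta_0-n}(s^{-1}+s^{-2})$. Put $\varepsilon=h^{\delta_0/4}$ and
$$
g(x)=\frac12\log\frac{x+\varepsilon^2}{1+\varepsilon^2}=\frac12\int_{\varepsilon^2}^\infty\frac{x-1}{x+s}\,\frac{ds}{1+s}.
$$
Integration in $s$ gives
$$
\Big|h^n\operatorname{tr}g(H)-c_\Omega\int g(|E(\zeta t(\xi))|^2)\,d\xi\Big|\le Ch^{\delta_0/2}. \tag{2.5}
$$

*Step 2: removing the regularization.* The quantity $|g(x)-\frac12\log x|$ is at most $\varepsilon|x-1|$ for $x\ge\varepsilon$, and at most $\frac12\log(1/x)$ for $x<\varepsilon$. Let $N_\varepsilon$ be the number of eigenvalues of $H$ below $\varepsilon$. Then
$$
|h^n\operatorname{tr}g(H)-\phi_h|\le C\varepsilon+h^nN_\varepsilon\log^+\|E(\zeta T)^{-1}\|. \tag{2.6}
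$$
If $|1-\zeta t(\xi)|\le s\le\frac12$, then $\big||p(\xi)|-|z|\big|\le Cs$. By homogeneity,
$$
|\{\xi:|1-\zeta t(\xi)|\le s\}|\le Cs^{\kappa'},\qquad\kappa'=\min\{1,n/2a\}. \tag{2.7}
$$
It follows that the integral term in (2.5) differs from $\phi_0$ by at most a constant times a positive power of $\varepsilon$.

The eigenvectors counted by $N_\varepsilon$ span a subspace of $L_2(\Omega)$ on which $\|(1-\zeta T)u\|\le C\varepsilon^{1/2}\|u\|$. By (2.2), $(T-T_0)\Pi$ has at most $C\varepsilon^{-\ell/2}h^{\ell\delta_0-n}$ singular values above $\varepsilon^{1/2}$. After imposing that many linear conditions, we have $\|(1-\zeta T_0)u\|\le C\varepsilon^{1/2}\|u\|$. Chebyshev's inequality, (2.7) and (1.4) now give
$$
h^nN_\varepsilon\le C\varepsilon^{\kappa'/2}+C\varepsilon^{-\ell/2}h^{\ell\delta_0}.
$$
Finally, $(1-\zeta T)^{-1}=1+\zeta(h^{2a}A-z)^{-1}$ on $L_2(\Omega)$. Collecting the estimates, we find $\delta_1>0$ such that
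$$
|\phi_h-\phi_0|\le Ch^{2\delta_1}\big(1+\log^+\|(A-h^{-2a}z)^{-1}\|\big).
$$
By (2.3), $\|\phi_h-\phi_0\|_{L_1(K)}\le Ch^{\delta_1}$.

*Step 3: counting.* Let $Z=\{|z|\le1,\ \alpha\le\arg z\le\beta\}$. Choose functions $\varphi_-\le1_Z\le\varphi_+$ with values in $[0,1]$ that agree outside the $\eta$-neighborhood of $\partial Z$ and satisfy $|\Delta\varphi_\pm|\le C\eta^{-2}$.

On the unit sphere, $\arg p-\alpha$ and $\arg p-\beta$ are nonzero real-analytic functions. So the inverse image of this neighborhood under $p$ has measure $O(\eta^c)$ for some $c>0$. Formula (2.4) gives
$$
h^nN(h^{-2a};\alpha,\beta)=c_\Omega|p^{-1}(Z)|+O(\eta^c+\eta^{-2}h^{\delta_1}).
$$
With $\eta=h^{\delta_1/4}$ and polar coordinates, this is (0.2).

*Step 4: completeness.* Let $v$ be orthogonal to all root vectors, and let $f\in L_2(\Omega)$. The principal parts of the resolvent at its poles take values in the root spaces. Hence $\psi(z)=((A-z)^{-1}f,v)$ is entire.

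The mean value inequality for the subharmonic function $\log^+|\psi|$, together with (2.3), shows that $\psi$ has order $0$. By (1.3), $\psi$ tends to $0$ along the negative axis. An entire function of order less than $\frac12$ that is bounded on a ray is constant, so $\psi=0$. Thus $v\perp D(A)$, and $v=0$. ∎

### 2.3 Failure on the ball

The following example uses a triangular structure of the same kind as in [Se86].

**Theorem 2.3.** *Let $\Omega$ be a ball, and let*
$$
p_c=Q_c^{\,a},\qquad Q_c=|\xi|^2+c(\xi_1+i\xi_2)^2,\qquad |c|<\sin\big(\tfrac\pi2\min\{1,1/a\}\big).
$$
*The Dirichlet realization $A_c$ has the same eigenvalues, with the same algebraic multiplicities, as the Dirichlet realization of $(-\Delta)^a$. For $c\neq0$, formula* (0.2) *fails, even for $\alpha=-\frac\pi2$, $\beta=\frac\pi2$.*

*Proof.* Since $|\arg Q_c|\le\arcsin|c|$, Assumption 1.1 (i) holds. The operator $(1+A_c)^{-1}$ is holomorphic in $c$ as a map $V'\to V$, hence also in the Schatten class of order $\ell$. So $\det E(\zeta(1+A_c)^{-1})$ is holomorphic in $c$.

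Rotations about the center in the $(x_1,x_2)$-plane show that $A_c$ is unitarily equivalent to $A_{e^{i\varphi}c}$ for all real $\varphi$. The determinant therefore depends only on $|c|$, so it is constant in $c$. This proves the first assertion.

The same argument gives $\int_{|\xi|=1}Q_c^{-n/2}\,dS=|S^{n-1}|$. For $c\ne0$ the argument of $Q_c$ is not constant, so $\int_{|\xi|=1}|Q_c|^{-n/2}\,dS>|S^{n-1}|$. The coefficient in (0.2) is then strictly larger than the true one, which is that of $(-\Delta)^a$. ∎

## 3. Boundary values of approximate eigenfunctions

In this chapter $\Omega$ is any of the domains $\Omega_\omega$, and
$$
z\in\Psi(S),\qquad |z|\ge c_1,\qquad r=2+|z|. \tag{3.1}
$$
Constants are independent of $\omega$ and $z$, by Lemma 1.2. Since $r\ge2$, constant factors can be absorbed into powers of $r$. We omit $r^+$ and $e^+$ when no confusion can arise.

We call $u\in V$ a *$\tau$-quasimode* if
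$$
\|u\|_V\le1,\qquad \|(P-z)u\|_{V'}<\tau .
$$

### 3.1 The first variation

Fix $s_0$ with $a+\frac12<s_0<\min\{3a+\frac12,\,a+\frac32\}$. By (a) and (b), $G$ maps $H^{a(s)}$ into $H^{a(s'+2a)}$ whenever $s'\le s$ and $a\le s'<a+\frac12$. So some power $G^{\ell_0}$ is bounded from $V'$ to $H^{a(s_0)}$.

For $u\in V$ put $\tilde u=(zG)^{\ell_0}u$. Then
$$
u-\tilde u=\sum_{0\le i<\ell_0}(zG)^iG(P-z)u,\qquad (P-z)\tilde u=(zG)^{\ell_0}(P-z)u\quad\text{in }\Omega .
$$
Since $s_0-2a<a+\frac12$, every $\tau$-quasimode satisfies
$$
\|\tilde u\|_{H^{a(s_0)}}\le r^C,\qquad \|u-\tilde u\|_V+\|(P-z)\tilde u\|_{\overline H^{s_0-2a}}\le r^C\tau. \tag{3.2}
$$
The function $\gamma\tilde u$ will serve as the boundary value of $u$.

**Lemma 3.1.** *For every $\tau$-quasimode $u$ and every $k$,*
$$
\Big|\langle[\mathcal Y_k,P]u,u\rangle-\Gamma(a+1)^2\int_{\partial\Omega}(Y_k\cdot\nu)\,p(\nu)\,(\gamma\tilde u)^2\,dS\Big|\le(rk)^C\tau. \tag{3.3}
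$$

*Proof.* Write $Y=Y_k$, and let $v\in\mathcal E_a$. Then $\mathcal Yv\in\mathcal E_{a-1}$, and $\mathcal Yv/d^{a-1}$ has the boundary value $a(Y\cdot\nu)\gamma v$. The function $r^+Pv$ is smooth up to the boundary, and $v$ vanishes there. Hence
$$
\int_\Omega(\mathcal YPv)\,v=-\int_\Omega Pv\,\mathcal Yv,\qquad\int_\Omega v\,\mathcal Yv=0 .
$$
Using (d) with $w=\mathcal Yv$, we get
$$
\langle[\mathcal Y,P]v,v\rangle=-2\langle(P-z)v,\mathcal Yv\rangle+\Gamma(a+1)^2\int_{\partial\Omega}(Y\cdot\nu)\,p(\nu)\,(\gamma v)^2\,dS .
$$
All terms are continuous on $H^{a(s_0)}$. For the first term on the right, note that $2a-s_0+1<a+\frac12$. Thus $\mathcal Y$ maps $H^{a(s_0)}$ into $\dot H^{2a-s_0}(\overline\Omega)$, the dual of $\overline H^{s_0-2a}(\Omega)$.

By density the identity holds for $v=\tilde u$. Now (3.3) follows from (3.2) and Lemma 1.2. ∎

### 3.2 Quasimodes with small boundary values

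Given $0<\sigma\le1$, call a quantity *moderate* if its norm is at most $r^C$, and *small* if its norm is at most $r^C\sigma^\vartheta$. Here $C$ and $\vartheta>0$ may change finitely many times, but are independent of $\omega$, $z$, $\sigma$ and $u$. By interpolation, a function that is small in one space of a scale and moderate in a higher one is small in the spaces strictly between them.

**Lemma 3.2.** *There are $C_0>0$ and $0<\vartheta\le1$ with the following property. If $u$ is a $\sigma$-quasimode with $\|\gamma\tilde u\|_{L_2(\partial\Omega)}\le\sigma$, then there is $u_0\in\dot H^{a+1}(\overline\Omega)$ such that $\|u-u_0\|_V\le r^{C_0}\sigma^\vartheta$, and each $r^{-C_0}\partial_ju_0$ is a $\sigma^\vartheta$-quasimode.*

*Proof.* Call $s$ *attained* if there is a moderate $v\in H^{a(s)}$ with $v-u$ small in $V$. By (3.2), $s_0$ is attained.

Suppose that $s$ is attained by $v$, and that $a+\frac12<s'<s<a+\frac32$. The function $v-\tilde u$ is small in $V$ and moderate in $H^{a(\min\{s,s_0\})}$. By interpolation and (c), its trace is small in $L_2(\partial\Omega)$, and hence so is $\gamma v$. Since $\gamma v$ is moderate in $H^{s-a-1/2}(\partial\Omega)$, it is small in $H^{s'-a-1/2}(\partial\Omega)$.

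Subtract from $v$ a lifting of $\gamma v$ that is small in $H^{a(s')}$. By (c), we obtain
$$
v_0\ \text{ moderate in }\dot H^{s'}(\overline\Omega),\qquad v_0-u\ \text{ small in }V. \tag{3.4}
$$
By (b), $zGv_0$ is moderate in $H^{a(s'+2a)}$. Moreover,
$$
zGv_0-u=zG(v_0-u)-G(P-z)u
$$
is small in $V$. So $s'+2a$ is attained.

After finitely many steps we obtain (3.4) with some $s'>a+1$. Put $u_0=v_0$. Then $(P-z)u_0$ is small in $\overline H^{-a}(\Omega)$ and moderate in $\overline H^{s'-2a}(\Omega)$, so it is small in $\overline H^{1-a}(\Omega)$. Therefore $\partial_ju_0$ is moderate in $V$, and $(P-z)\partial_ju_0=\partial_j(P-z)u_0$ is small in $V'$. ∎

From now on $\vartheta$ denotes the exponent in Lemma 3.2. The next theorem shows that an almost singular $A-z$ has quasimodes with boundary values that are not too small.

**Theorem 3.3.** *There is $C_1$ with the following property. Let $0<\tau_i\le\sigma_i\le1$ and $\tau_{i+1}=\sigma_i^\vartheta$ for $0\le i<J$, and let $\tau_J\le r^{-C_1}$. Assume that for each $i<J$, every $\tau_i$-quasimode $u$ satisfies $\|\gamma\tilde u\|_{L_2(\partial\Omega)}\le\sigma_i$. Then*
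$$
\|(A-z)^{-1}\|\le C/\tau_0. \tag{3.5}
$$

*Proof.* The map $r^+(P-z)\colon V\to V'$ is Fredholm of index $0$. It therefore suffices to exclude a $\tau_0$-quasimode $u$ with $\|u\|_V=1$. Suppose there is one. We use the word "small" with $\sigma=\tau_J$.

Repeated application of Lemma 3.2 gives functions $u_\alpha\in V$, for $|\alpha|\le J$, such that $r^{-C_0|\alpha|}u_\alpha$ is a $\tau_{|\alpha|}$-quasimode and
$$
\|\partial^\alpha u-u_\alpha\|_{H^{a-|\alpha|}}\le r^C\tau_{|\alpha|}. \tag{3.6}
$$
Let $w\in S$ satisfy $\Psi(w)=z$, so that $c\le|w|\le r^C$. Put
$$
F(\xi)=Q(\xi)-w|\xi|^{2m'}=|\xi|^{2m'}(q(\xi)-w).
$$
Both $F(\xi)$ and $\langle\xi\rangle^J$ are polynomials of degree $J$. By (3.6), there are moderate $v,v'\in V$ such that $F(D)u-v$ and $\langle D\rangle^Ju-v'$ are small in $H^{a-J}$.

Put $u'=\langle D\rangle^{-J}v'$. Then $u'$ is moderate in $H^{a+J}$, the difference $u'-u$ is small in $H^a$, and $F(D)u'-v$ is small in $H^{a-J}$. With dualities over $\mathbb R^n$,
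$$
\langle(P-z)u',\overline{F(D)u'}\rangle=\langle(P-z)u',\overline{F(D)u'-v}\rangle+\langle(P-z)(u'-u),\bar v\rangle+\langle(P-z)u,\bar v\rangle .
$$
The first two terms on the right are small. The third is small because $v$ is supported in $\overline\Omega$ and $u$ is a quasimode.

On the other hand, (1.1) gives
$$
\operatorname{Re}\big[(p-z)\overline F\,\big]\ge c(|q|+|w|)^{b-1}|\xi|^{-2m'}|F|^2\ge r^{-C}\langle\xi\rangle^{2a-J}|F|^2 .
$$
Thus $F(D)u'$ is small in $H^{a-J/2}$, and so $F(D)u$ is small in $H^{a-J}$.

It remains to use the compact support of $u$. The polynomial $\zeta\mapsto F(\xi+\zeta e_n)$ has leading coefficient $Q(e_n)\neq0$. Malgrange's lemma [R91, Lemma 8.3] gives
$$
|Q(e_n)|\,|\hat u(\xi)|\le\frac1{2\pi}\int_0^{2\pi}\big|(F\hat u)(\xi+e^{i\varphi}e_n)\big|\,d\varphi .
$$
The function $(F\hat u)(\cdot+\zeta e_n)$ is the Fourier transform of $e^{-i\zeta x_n}F(D)u$, and $F(D)u$ is supported in a fixed compact set. Hence $\|u\|_{H^{a-J}}\le C\|F(D)u\|_{H^{a-J}}$.

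Since $\langle\xi\rangle^J\le C|F(\xi)|+r^C$, it follows that $u$ is small in $H^a$. For large $C_1$ this contradicts $\|u\|_V=1$. ∎

## 4. Spectral asymptotics on almost every domain

We write $A_\omega$ for the realization on $\Omega_\omega$, and $\mathbb P$, $\mathbb E$ for probability and expectation. In Section 4.1, $z$ is fixed and satisfies (3.1).

### 4.1 Quasimodes rarely have large boundary values

**Lemma 4.1.** *Let $0<\sigma\le1$ and $\tau>0$. The probability that there is a $\tau$-quasimode $u$ on $\Omega_\omega$ with $|\langle[\mathcal Y_k,P]u,u\rangle|>\sigma$ is at most*
$$
(rk)^C\,\varepsilon_k^{-1}\,\tau\,\sigma^{-2}. \tag{4.1}
$$

*Proof.* After transport to $V_0$, the event is a union of open sets, so it is measurable. Fix all $\omega_i$ with $i\ne k$, and let $y=\varepsilon_k\omega_k$. Consider the symmetric bilinear forms
$$
\mathfrak a_y(u,v)=\langle(P_\omega-z)u,v\rangle\quad\text{on }V_0 .
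$$
By Lemma 1.2, the derivative $\mathfrak a_y'$ has norm and Lipschitz constant at most $M=Ck^C\ge1$. Call $y$ *bad* if there is $u$ with
$$
\|u\|_{V_0}\le1,\qquad\|\mathfrak a_y(u,\cdot)\|<\tau,\qquad|\mathfrak a_y'(u,u)|>\sigma .
$$

By (1.4), there is an integer $L\le r^C$ that exceeds the dimension of every subspace of $V_0$ on which
$$
\tfrac12c_0\|u\|_{V_0}^2\le|z|\,\|u\|_{L_2}^2. \tag{4.2}
$$
Put
$$
c_2=\tfrac18\min\{1,c_0\},\qquad \Delta=\frac{c_2\sigma}{LM^2},\qquad\eta=\frac{16L\tau}\sigma .
$$
We may assume that $\tau\le M\Delta$, since otherwise (4.1) exceeds $1$ for a suitable $C$.

We claim that an interval of length at most $\Delta$ cannot contain $L$ bad points at mutual distances at least $\eta$. Suppose that $y_1,\dots,y_L$ are such points, with corresponding vectors $u_1,\dots,u_L$. Put $g_{ij}=\mathfrak a'_{y_1}(u_i,u_j)$. Then
$$
|g_{ii}|\ge\sigma-M\Delta\ge\tfrac34\sigma .
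$$
By symmetry of the forms, both $\mathfrak a_{y_i}(u_i,u_j)$ and $\mathfrak a_{y_j}(u_i,u_j)$ have modulus less than $\tau$. Their difference is $(y_i-y_j)g_{ij}$, up to an error of at most $M\Delta|y_i-y_j|$. So for $i\ne j$,
$$
|g_{ij}|\le\frac{2\tau}\eta+M\Delta\le\frac\sigma{4L}.
$$
The matrix $g=(g_{ij})$ therefore satisfies $|g\mathbf c|\ge\frac12\sigma|\mathbf c|$ for all $\mathbf c\in\mathbb C^L$.

Let $u=\sum_j\mathbf c_ju_j$. Since $(g\mathbf c)_i=\mathfrak a'_{y_1}(u_i,u)$, we get
$$
|\mathbf c|\le2M\sqrt L\,\sigma^{-1}\|u\|_{V_0}.
$$
In particular, the $u_j$ are linearly independent. Furthermore,
$$
\|\mathfrak a_{y_1}(u,\cdot)\|\le(\tau+M\Delta)\sqrt L\,|\mathbf c|\le4c_2\|u\|_{V_0}\le\tfrac12c_0\|u\|_{V_0}.
$$
Testing with $\bar u$ and using (1.2), we obtain (4.2) on a space of dimension $L$. This contradiction proves the claim.

The bad points in each such interval thus have measure at most $2L\eta$. The interval $[-\varepsilon_k,\varepsilon_k]$ is covered by at most $3/\Delta$ such intervals. So the conditional probability is at most $3L\eta/(\varepsilon_k\Delta)$. Fubini's theorem gives (4.1). ∎

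**Proposition 4.2.** *There is $C_2$ such that the following holds for all $x\ge\log r$. Let $\sigma=e^{-x}$ and $\tau=\exp(-C_2x^B)$. Then $\tau\le\sigma$, and outside an event of probability at most $e^{-x}$, every $\tau$-quasimode satisfies $\|\gamma\tilde u\|_{L_2(\partial\Omega_\omega)}\le\sigma$.*

*Proof.* Powers of $r$ and of $1/\sigma$, as well as constants, are all bounded by $e^{Cx}$.

Let $u$ be a $\tau$-quasimode, put $f=\gamma\tilde u$, and suppose that $\|f\|>\sigma$, with norms in $L_2(\partial\Omega_\omega)$. By (3.2), $f$ has norm at most $r^C$ in a Sobolev space of fixed positive order. Mollification gives $f_1$ with
$$
\|f-f_1\|\le\tfrac1{10}\|f\|,\qquad\|f_1\|_{C^{2n+1}}\le e^{Cx}.
$$
Put
$$
\psi=\frac{\bar f_1^{\,2}}{|f_1|^2+\eta^2},\qquad\eta^2=\frac{\sigma^2}{10|\partial\Omega_\omega|}.
$$
Then $|\psi|\le1$ and $\psi f_1^2\ge|f_1|^2-\eta^2$. Hence
$$
\Big|\int_{\partial\Omega_\omega}\psi f^2\,dS\Big|\ge\|f_1\|^2-\tfrac1{10}\sigma^2-\|f-f_1\|\,\|f+f_1\|\ge\tfrac12\|f\|^2 .
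$$

Choose a smooth complex vector field $Y$ with $(Y\cdot\nu)p(\nu)=\psi$ on $\partial\Omega_\omega$ and $\|Y\|_{C^{2n+1}}\le e^{Cx}$. By (1.5), applied to $Y\circ\Phi_\omega$, we have $Y=\sum c_kY_k$ on $\overline\Omega_\omega$, with $\sum k|c_k|\le e^{Cx}$. The integrals
$$
I_k=\int_{\partial\Omega_\omega}(Y_k\cdot\nu)\,p(\nu)\,f^2\,dS
$$
are bounded by $C\|f\|^2$, and $|\sum c_kI_k|\ge\frac12\|f\|^2$. For a large fixed $C'$, the terms with $k>e^{C'x}$ contribute at most $\frac14\|f\|^2$. So $|I_k|\ge e^{-Cx}$ for some $k\le e^{C'x}$.

If $C_2$ is large, Lemma 3.1 gives
$$
|\langle[\mathcal Y_k,P]u,u\rangle|>e^{-C''x}
$$
for this $k$, with $C''$ independent of $C_2$. For $k\le e^{C'x}$, (1.6) gives $\varepsilon_k^{-1}\le\exp(Cx^B)$. Summing (4.1) over these $k$, we see that the whole event has probability at most $\tau\exp(Cx^B)$. This is at most $e^{-x}$ for large $C_2$. ∎

### 4.2 The resolvent estimate

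**Theorem 4.3.** *Let $B'=B^J$. There is $C$ such that for all $z\in\mathbb C$ and all $x\ge C\log(2+|z|)$,*
$$
\mathbb P\big(\|(A_\omega-z)^{-1}\|>\exp(Cx^{B'})\big)\le Je^{-x}. \tag{4.3}
$$
*For almost every $\omega$,*
$$
\int_{|z|\le\rho}\log^+\|(A_\omega-z)^{-1}\|\,d^2z=O\big(\rho^2(\log\rho)^{B'+2}\big). \tag{4.4}
$$

*Proof.* By (1.3) we may assume (3.1). Define $x_J=x$ and, for $i=J-1,\dots,0$,
$$
x_i=C_2(x_{i+1}/\vartheta)^B,\qquad \sigma_i=e^{-x_{i+1}/\vartheta}.
$$
Put $\tau_i=e^{-x_i}$ for $0\le i\le J$. Then $\tau_i\le\sigma_i$, $\tau_{i+1}=\sigma_i^\vartheta$ and $x_0\le Cx^{B'}$. Also $\tau_J\le r^{-C_1}$ when $x\ge C_1\log r$.

By Proposition 4.2, each of the $J$ hypotheses on quasimodes in Theorem 3.3 holds outside an event of probability at most $\sigma_i\le e^{-x}$. This proves (4.3).

Integrating the tail estimate, we get
$$
\mathbb E\log^+\|(A_\omega-z)^{-1}\|\le C\big(\log(2+|z|)\big)^{B'} .
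$$
It follows that
$$
\sum_{j\ge1}4^{-j}j^{-B'-2}\int_{|z|\le2^j}\log^+\|(A_\omega-z)^{-1}\|\,d^2z
$$
has finite expectation. It is therefore finite almost surely, which gives (4.4). ∎

### 4.3 Weyl's law and completeness

We can now combine the three steps.

**Theorem 4.4.** *Let $p$ satisfy Assumption* 1.1*. Let $\Omega_0\subset\mathbb R^n$, $n\ge2$, be any bounded open set with $C^\infty$ boundary, and let $\Omega_\omega$ be the smooth domains* (1.7)*. For almost every $\omega$, the Dirichlet realization $A_\omega$ of $p(D)$ on $\Omega_\omega$ has the following properties.*

$1^\circ$ *Let $-\frac\pi2\le\alpha<\beta\le\frac\pi2$, where $\arg p$ is not identically $\alpha$ or $\beta$. The number of eigenvalues with $|\lambda|\le\rho$ and $\alpha\le\arg\lambda\le\beta$, counted with algebraic multiplicity, is*
$$
\frac{|\Omega_\omega|\,\rho^{n/2a}}{n(2\pi)^n}\int_{|\xi|=1,\ \alpha\le\arg p\le\beta}|p|^{-n/2a}\,dS+O(\rho^{n/2a-\delta})\quad\text{for }\rho\to\infty,
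$$
*for some $\delta>0$.*

$2^\circ$ *With $C_\Omega$ as in* (0.1)*, there is $\delta'>0$ such that*
$$
|\lambda_j|=(j/C_{\Omega_\omega})^{2a/n}\big(1+O(j^{-\delta'})\big).
$$
*In particular, $|\lambda_j|/s_j(A_\omega)\to1$.*

$3^\circ$ *The root vectors of $A_\omega$ are complete in $L_2(\Omega_\omega)$.*

*Proof.* Estimate (4.4) implies (2.3), so $1^\circ$ and $3^\circ$ follow from Theorem 2.2. For $2^\circ$, take $\alpha=-\frac\pi2$ and $\beta=\frac\pi2$, invert the counting function, and compare with (0.1). ∎

**Remark 4.5.** Taking $\varepsilon_k=\varepsilon e^{-(\log k)^2}$ with $\varepsilon\to0$ shows that the domains satisfying $1^\circ$–$3^\circ$ are $C^\infty$-dense. For the symbols $p_c$ of Theorem 2.3 with $c\ne0$, the spectrum on the ball is real. On almost every perturbation (1.7) of the ball, however small, the arguments of the eigenvalues are dense in $[-a\arcsin|c|,\,a\arcsin|c|]$, and the proportion of real eigenvalues tends to zero.

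**Remark 4.6.** The algebraic form of $p$ is used in Theorem 3.3, where it limits the number of differentiations to $J$, and in Step 3 of the proof of Theorem 2.2. We have not proved Theorem 4.4 for every smooth even symbol. Variable coefficients are not treated, since Lemma 3.2 uses that $P$ commutes with derivatives.
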